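\documentclass[leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\SA}{\mathsf{A}}
\newcommand{\Sq}[1]{\mathsf{Sq}^{#1}}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\mmf}{\mathit{mmf}}
\newcommand{\MGL}{\mathit{MGL}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
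\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title{Motivic modular forms over the integers and $\SA//\SA(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a $2$-complete motivic $E_\infty$-ring spectrum $\mmf$ over
$\Spec\Z$ whose Betti realization is $\tmf$. Over every base scheme, its
mod $2$ motivic cohomology is $\SA//\SA(2)$. The construction passes through
a $C_2$-equivariant form of $\tmf$, which we obtain from the Tate-valued
Frobenius.
\end{abstract}

\keywords{Motivic stable homotopy theory, topological modular forms,
Steenrod algebra, Adams spectral sequence}

\maketitle

\section{Introduction}

The quotient $A//A(n)$ of the classical mod $2$ Steenrod algebra is the
cohomology of a spectrum for exactly three values of $n$. The spectra are
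$H\Z$, $ko$, and $\tmf$. Each has an Adams spectral sequence whose $E_2$-term
is an $\Ext$ group over a finite algebra, and $\tmf$ is the closest of the
three to the sphere.

It is natural to ask for the same spectra in motivic homotopy theory. Isaksen
and Shkembi \cite{IS} realized $\SA//\SA(1)$ over $\Spec\C$, after completion
at $2$. Ananyevskiy, R\"ondigs, and {\O}stv{\ae}r \cite{ARO} did so over all
fields of characteristic not $2$, and their spectrum $kq$ is now available over
$\Spec\Z$ \cite{KRO}. Gheorghe, Isaksen, Krause, and Ricka \cite{GIKR} realized
$\SA//\SA(2)$ over $\Spec\C$, and conjectured that such a spectrum of motivic
modular forms exists over any smooth base. See also \cite[Problem 8.3]{IO}.
A construction over $\Spec\R$ was proposed in the preprint \cite{Ricka}, but
the recent literature regards the problem as open over $\R$ \cite{Emming} and
over fields other than $\C$ in general \cite{Morris}.

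We solve this problem over every base. Working $2$-complete, as in \cite{IS}
and \cite{GIKR}, we construct a cellular $E_\infty$-ring $\mmf$ over $\Spec\Z$
whose complex Betti realization is the $E_\infty$-ring $\tmf$
(Theorem~\ref{thm:Z}). For every scheme $S$, its pullback to $S$ satisfies
\[
H^{*,*}(\mmf)\cong\SA//\SA(2)
\]
(Theorem~\ref{thm:cohomology}). Over a field of characteristic not $2$, this
completes the list of realizable quotients $\SA//\SA(n)$. Over $\R$, it
supplies the Adams spectral sequence whose $E_2$-term was computed by Emming
\cite{Emming}.

When $2$ is not invertible on $S$, we rely on the Hopkins--Morel isomorphism
and the description of the dual Steenrod algebra in the recent preprint of
Bachmann and Hopkins \cite{BH}. The results over $\Z[1/2]$-schemes do not
depend on that preprint.

Our starting point is that $\Spec\Z[1/2]$ looks $2$-adically like
$\R P^\infty\vee S^1$, an observation of Dwyer and Friedlander that Bachmann
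and {\O}stv{\ae}r \cite{BO} brought into motivic homotopy theory. It suggests
building a motivic spectrum from a $C_2$-spectrum together with an
automorphism of the underlying spectrum. We do this with a cellular version of
the Chow $t$-structure \cite{BKWX}. The idea of recovering motivic spectra by
truncating Galois-equivariant ones comes from \cite{GIKR}, \cite{BHS}, and
\cite{BBX}. The automorphism that we need is Davies' Adams operation
$\psi^3$ \cite{Davies}.

Two difficulties remain. The first is to find the $C_2$-spectrum. As in
\cite{Ricka}, where the suggestion is credited to Hill, we prescribe its
geometric fixed points inside $\tmf^{tC_2}\simeq\prod_i\Sigma^{8i}ko$. They
should consist of the factors with $i\geq0$. This is not a connective cover,
so it has no evident multiplication. We cut it out as an $E_\infty$-ring by
means of the $K(1)$-localized Tate-valued Frobenius. The second difficulty is
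to extend across the prime $2$. We reduce the obstruction to a single Laurent
series, and we use the $K(1)$-local operation $\theta$ to show that this
series is a polynomial.

\subsection{Organization}
Section~\ref{sec:alg} fixes notation and records the results that we quote.
Section~\ref{sec:background} treats connective covers. We construct the
equivariant form of $\tmf$ in Section~\ref{sec:equivariant}. We then construct
$\mmf$ over $\Z[1/2]$ in Section~\ref{sec:half}, and over $\Z$ in
Section~\ref{sec:Z}. Section~\ref{sec:cohomology} computes the cohomology.
A reader who is willing to invert $2$ on the base may skip Section~\ref{sec:Z}.

\section{Algebraic definitions}\label{sec:alg}

\subsection{The motivic Steenrod algebra}
An element of $\pi_{a,b}$ has \emph{weight} $b$, \emph{coweight} $a-b$, and
\emph{Chow degree} $a-2b$. Let $H$ be Spitzweck's mod $2$ motivic cohomology
spectrum \cite{Spitzweck}, which is pulled back from $\Spec\Z$ to any base
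$S$. Put $\M_2=H^{*,*}(S)$ and $\SA=H^{*,*}H$. Let $L=\Z_2[x_1,x_2,\dots]$ be
the $2$-adic Lazard ring, graded by weight.

\begin{theorem}[\cite{Spitzweck} for ${\Z[1/2]}$, \cite{BH} for $\Z$]
\label{thm:HM}
Over $\Z[1/2]$ and over $\Z$, the map $\MGL/(x_1,x_2,\dots)\to H\Z$ is a
$2$-adic equivalence, and $H\wedge H$ is the free $H$-module on the Milnor
monomials in the $\tau_i$ and $\xi_i$.
\end{theorem}

\begin{definition}
Let $\SA//\SA(n)$ be the quotient of $\SA$ by the left ideal generated by
$\Sq{1},\Sq{2},\dots,\Sq{2^n}$.
\end{definition}

\begin{lemma}\label{lem:coeff}
Over $\Z[1/2]$, the elements $\tau^i\rho^k$ and $\tau^i[2]$ with $i,k\geq0$
form a basis of $\pi_{*,*}H$, where $\tau\in\pi_{0,-1}$ and
$\rho,[2]\in\pi_{-1,-1}$. Over $\Z$, one omits the single element $[2]$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{BO}, the ring for $\Z[1/2]$ is the fiber product of
those for $\R$ and $\F_3$ over that for $\C$. For $\Z$, use the localization
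sequence. The mod $2$ motivic cohomology of $\Spec\F_2$ is $\F_2$, and the
boundary of $[2]$ is $1$.
\end{proof}

Over either base, let $\overline{\SA}=\F_2\otimes_{\M_2}\SA$. Base change
identifies it with the $\C$-motivic Steenrod algebra modulo $\tau$, the Hopf
algebra dual to $\F_2[\xi_1,\xi_2,\dots]\otimes E(\tau_0,\tau_1,\dots)$.
Therefore $\F_2\otimes_{\M_2}\SA//\SA(2)$ has the same bigraded dimensions as
\begin{equation}\label{eq:size}
\F_2[\xi_1^4,\xi_2^2,\xi_3,\dots]\otimes E(\tau_3,\tau_4,\dots).
\end{equation}

\subsection{Topological modular forms}
Classical and equivariant spectra are completed at $2$. For a $C_2$-spectrum
$E$, we write $E^e$ for the underlying spectrum and $\Phi E$ for the geometric
fixed points. We put $S^{a,b}=S^{a-b+b\sigma}$.

Following \cite{HM}, we call $E$ \emph{strongly even} if $\pi_{2n-1}E^e$ and
$\pi^{C_2}_{2n-1,n}E$ vanish and $\pi^{C_2}_{2n,n}E\to\pi_{2n}E^e$ is
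bijective for all $n$. In this case the cofiber sequence
$C_{2+}\to S^0\to S^\sigma$ gives
\begin{equation}\label{eq:even}
\pi^{C_2}_{2n+1,n}E=a_\sigma\cdot\pi^{C_2}_{2n+2,n+1}E,
\qquad \pi^{C_2}_{2n-2,n}E=0.
\end{equation}
The Real bordism spectrum $MU_\R$ is strongly even, and $\Phi MU_\R=MO$.

Put $M=MU_*\tmf$, $R=\tmf^{tC_2}$ for the trivial action, and
$B=L_{K(1)}\tmf$. Let $f=j^{-1}=\Delta/c_4^3$.

\begin{theorem}\label{thm:tmf}\mbox{}
\begin{enumerate}
\item \cite{Mathew} We have $H^*\tmf=A//A(2)$. The ring $M$ classifies cubic
curves with a coordinate on the formal group.
\item \cite{LN} The $E_\infty$-$\tmf$-algebra $\tmf_1(3)$ has cohomology
$A//E(2)$ and homotopy $\Z_2[a_1,a_3]$. It carries the formal group of
$y^2+a_1xy+a_3y=x^3$.
\item \cite{HM} The group $C_2$ acts on $\tmf_1(3)$ by $\tmf$-algebra maps.
The connective cover of the associated cofree $C_2$-spectrum, again written
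$\tmf_1(3)$, is strongly even and Real orientable.
\item \cite{BR} As a spectrum, $R\simeq\prod_{i\in\Z}\Sigma^{8i}ko$.
\item \cite{Hopkins} The ring $\pi_*B$ is the $2$-completion of $KO_*[f]$.
\item \cite[Theorem B]{Davies} There is an $E_\infty$-map
$\psi^3\colon\tmf\to\tmf$ that commutes, as an $E_\infty$-map, with the
$q$-expansion $\tmf\to KO[[q]]$. Here $KO[[q]]$ is the completion of
$KO\wedge\mathbb{N}_+$, on which $\psi^3$ acts through $KO$.
\end{enumerate}
\end{theorem}

The map $\psi^3$ is an equivalence because $H^*\tmf$ is cyclic. By
$q$-expansion, it acts rationally on $\pi_{2n}\tmf$ as multiplication by
$3^n$. For the curve in (2), we have modulo $2$
\begin{equation}\label{eq:curve}
c_4=a_1^4,\qquad \Delta=a_3^3(a_1^3+a_3),\qquad
[2](t)=a_1t^2+a_3t^4+\cdots.
\end{equation}

\section{Background on motivic spectra}\label{sec:background}

In this section the base is $\Z[1/2]$ or $\Z$. Let $\cC$ be the
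$\infty$-category of $2$-complete objects among cellular motivic spectra, with
unit $\one$. Sums and smash products are completed. An object $X$ is
\emph{$\MGL$-complete} if $X\simeq\Tot(\MGL^{\wedge\bullet+1}\wedge X)$. The
$\eta$-completed spheres are $\MGL$-complete \cite[Theorem 2.3]{BO}.

By Theorem~\ref{thm:HM}, $\MGL$ has its usual slice filtration $F^q$, with
quotients $\Sigma^{2q,q}H\Z\otimes L_q$, and $F^q$ is $q$-connective in the
homotopy $t$-structure \cite{Spitzweck,Spitzweck2}. The base has finite
dimension, so each $\pi_{a,b}(F^q/2)$ vanishes for large $q$.
Lemma~\ref{lem:coeff} now shows that $\pi_{*,*}\MGL$ vanishes in negative
Chow degrees and in negative coweights. In Chow degree zero it is a quotient
of $L$, and so it equals $L$ by Betti realization.

\subsection{Connective covers}

\begin{definition}
An object $X$ of $\cC$ is \emph{$n$-connective} if $\MGL_{*,*}X$ vanishes in
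Chow degrees less than $n$, and \emph{connective} if it is $0$-connective. An
object $N$ is \emph{negative} if $\pi_{*,*}(N/2)$ vanishes in non-negative
Chow degrees. It is \emph{truncated} if $\Sigma^{-1}N$ is negative, and
\emph{bounded} if some desuspension is negative.
\end{definition}

An object $X$ is connective exactly when $\MGL\wedge X$ is built from the
modules $\Sigma^{2n,n}\MGL$ by colimits and extensions. Hence the connective
objects define a $t$-structure compatible with the smash product. Its
connective cover functor $C$ is lax symmetric monoidal. We will often use that
a derived $2$-complete group $G$ with $G/2=0$ is zero.

\begin{lemma}\label{lem:cover}\mbox{}
\begin{enumerate}
\item If $N$ is negative, then $\MGL\wedge N$ is negative and $N$ is
$\MGL$-complete.
\item If $X$ is connective and $N$ is negative, then $\Map(X,N)$ is
contractible.
\item If $\MGL_{*,*}X$ is torsion-free in Chow degree $-1$, then the cofiber
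of $CX\to X$ is negative. In particular, $\MGL_{*,*}CX$ is the part of
$\MGL_{*,*}X$ in non-negative Chow degrees.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be the fiber of $\one\to\MGL$. Both $\MGL$ and $\Sigma I$ are filtered
colimits of finite complexes with cells $S^{2n,n}$, so smashing with them
preserves negative objects. Thus $\lim_s I^{\wedge s}\wedge N=0$, which proves
(1). For (2), resolve $N$ by the negative $\MGL$-modules
$\MGL^{\wedge\bullet+1}\wedge N$.

For (3), the small object argument gives a cofiber sequence $X'\to X\to X''$
in which $X''$ is negative and $X'$ is built from the $S^{2n-1,n}/2$ by
colimits and extensions. Then $X'$ is $(-1)$-connective. Let $G$ be the part
of $\MGL_{*,*}X'$ in Chow degree $-1$. The group $G/2$ is generated by the
images of torsion elements of $G$. But $G$ embeds in $\MGL_{*,*}X$ by (1), so
it is torsion-free. Hence $G=0$, and $X'=CX$ by (2).
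\end{proof}

For connective $X$, let $X_0$ be its $0$-truncation in this $t$-structure. It
is an $E_\infty$-ring if $X$ is. If $\MGL_{2*,*}X$ is torsion-free, then
Lemma~\ref{lem:cover} shows that $X_0$ is truncated, with
$\MGL_{*,*}X_0=\MGL_{2*,*}X$. In particular,
\[
\pi_{*,*}(\MGL\wedge\one_0)=L,\qquad \pi_{*,*}(H\wedge\one_0)=\F_2.
\]
Smashing a connective $\MGL$-module with $\one_0$ does not change its homotopy
in the lowest Chow degree. So this operation detects equivalences between
such modules.

\subsection{Pure motivic spectra}

\begin{definition}
A connective object $X$ is \emph{pure} if
$M(X)=\pi_{*,*}(\MGL\wedge\one_0\wedge X)$ is concentrated in Chow degree zero
and in non-negative weights, and is finitely generated over $\Z_2$ in each
weight. In this case $M(X)=\MGL_{2*,*}X$.
\end{definition}

\begin{lemma}\label{lem:cells}
Let $X$ be pure.
\begin{enumerate}
\item There is a natural isomorphism
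$\pi_{2n+s,n}(H\wedge\one_0\wedge X)\cong\Tor^L_s(\F_2,M(X))_n$.
\item If $X$ is $\MGL$-complete, then it is built from $\eta$-completed
spheres, with one cell of dimension $(2n+s,n)$ for each element of a basis
of this group.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the K\"unneth spectral sequence over $\MGL\wedge\one_0$, which
collapses for degree reasons.

For (2), choose a minimal free resolution of $M(X)$. Realize its first term by
a map from a free $\MGL$-module to $\MGL\wedge X$, pass to the fiber, and
repeat. By purity, the successive fibers are connective and have the
successive syzygies in Chow degree zero. So $\MGL\wedge X$ has an
$\MGL$-module cell structure with the stated cells. There are finitely many in
each coweight. They can be attached in order of coweight, because
$\pi_{*,*}\MGL$ vanishes in negative coweights.

Put $X^0=X$. Suppose that $X^m$ is $\MGL$-complete and that $\MGL\wedge X^m$
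consists of the cells of coweight at least $m$. The homotopy of each layer
$I^{\wedge s}\wedge\MGL\wedge X^m$ of its Adams--Novikov tower vanishes in
coweights less than $m$. Thus the cells of coweight $m$ lift to
$\pi_{*,*}X^m$. Let $X^{m+1}$ be the cofiber of the resulting map from a wedge
of $\eta$-completed spheres. The tower also shows that $\pi_{*,*}X^m$ vanishes
in coweights less than $m-1$. So the colimit of the $X^m$ is zero, and $X$ is
the colimit of the fibers of $X\to X^m$.
\end{proof}

\section{Equivariant topological modular forms}\label{sec:equivariant}

\subsection{An eight-cell complex}
The following is an instance of J.~Smith's construction
\cite[Appendix C]{Ravenel}, which was used over $\R$ in \cite{BGL}.

\begin{lemma}\label{lem:D}
There is a retract $D$ of a finite $C_2$-complex with cells $S^{2n,n}$ such
that $\Phi D$ has cells only in dimensions $0$ through $6$ and
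$H^*D^e\cong A(2)//E(2)$ over $A(2)$. There is an equivariant map
$D\to\tmf_1(3)$ which is the unit on the bottom cell of $D^e$ and induces an
underlying equivalence $\tmf\wedge D\to\tmf_1(3)$.
\end{lemma}

\begin{proof}
The Hopf maps $\eta\in\pi_{1,1}$ and $\nu\in\pi_{3,2}$ satisfy $\eta\nu=0$
\cite{DI}. Form $V=S^{0,0}\cup_\eta e^{2,1}\cup_\nu e^{6,3}$. Up to a shift,
$H^*V^e$ is the span of $x,x^2,x^4$ in $H^*\C P^4$. Let $e\in\Z_2[\Sigma_3]$
lift a primitive idempotent of the matrix block of $\F_2[\Sigma_3]$, and put
$D=\Sigma^{-2,-1}e(V^{\wedge3})$. The ranks of $e$ on the trivial,
three-dimensional permutation, and regular representations are $0$, $1$, and
$2$. Hence $H^*D^e$ has dimension $8$. The cells of $\Phi V$ have dimensions
$0,1,3$, so the same count puts $H_*\Phi D$ in degrees $0$ through $6$.

Since $H^*D^e$ is even, it is a module over the eight-dimensional Hopf algebra
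$A(2)//E(2)$, whose top class is $\mathrm{Sq}(6,2)$. Let $\alpha_i$
(respectively $\beta_i$) be the tensor with $x^2$ in position $i$ and $x$
(respectively $x^4$) elsewhere. The Cartan formula gives
$\mathrm{Sq}(6,2)\alpha_i=\sum_{k\neq i}\beta_k$. So $\alpha_1+\alpha_2$ goes
to $\beta_1+\beta_2$, and the operation is injective on the two-dimensional
simple summand. The top class therefore acts non-trivially on $H^*D^e$, which
must be free of rank one.

Strong evenness makes $\tmf_1(3)\wedge D^\vee$ a retract of a sum of spectra
$\Sigma^{2n,n}\tmf_1(3)$. So any extension of the unit over $D^e$ lifts to an
equivariant map. The induced map $A//E(2)\to H^*(\tmf\wedge D^e)\cong A//E(2)$
preserves the generator, and is an isomorphism.
\end{proof}

\subsection{The Tate-valued Frobenius}
There are two $E_\infty$-maps $\tmf\to R$: the canonical map $\can$, and the
Tate-valued Frobenius $\varphi$ \cite[Section IV.1]{NS}. Put $B'=L_{K(1)}R$
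and $K=\pi_0B'/2$. Let $Y=S/2\wedge S/\eta$, and choose a $v_1$-self map
$v\colon\Sigma^2Y\to Y$ \cite{DM}. Recall that $ko_*Y=F_2[v]$, where
$F_2=\F_2$ lies in degree zero, and that smashing with $v^{-1}Y$ is the same
as $K(1)$-localizing and smashing with $Y$.

By Theorem~\ref{thm:tmf}(4) and (5), both $B$ and $B'$ have torsion-free
$\pi_0$, and their homotopy groups are $KO_*\otimes\pi_0$. Hence
\[
\pi_*(B\wedge Y)=\F_2[f][v^{\pm1}],\qquad \pi_*(B'\wedge Y)=K[v^{\pm1}].
\]

\begin{lemma}\label{lem:Tate}
Let $J=\varphi(f)\in K$.
\begin{enumerate}
\item We have $K=\F_2((J^{-1}))$.
\item The group $\pi_{2n}(R\wedge Y)$ is the subgroup of $Kv^n$ given by the
series whose terms $J^k$ satisfy $4k\leq n$. The odd groups vanish.
\item The element $\can(f)$ is a square in $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R_1=\tmf_1(3)^{tC_2}$ for the \emph{trivial} action, so that
$R_1\simeq R\wedge D^e$ and $\pi_*R_1=\Z_2[a_1,a_3]((t))/[2](t)$. Work modulo
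$2$. In the coordinates $t=x/y$ and $w=1/y$, the curve is $w=t^3+wp$, where
$p=a_1t+a_3w$. The inverse of $t$ is $t/(1+p)$, so $[2](t)$ is a unit multiple
of $tp$. Also $p(1+a_3w)=a_1t+a_3t^3$. Therefore
\[
\pi_*R_1/2=\F_2[[s]][t^{\pm1}],\qquad s=a_1t=a_3t^3.
\]
We set $t=1$ in homogeneous formulas.

We first compute the image of $J$ in $\F_2((s))$. The map $\varphi$ for
$\tmf_1(3)$ takes the complex orientation $x$ to another orientation
$\ell(x)=x+cx^2+\cdots$. On $H\F_2$ it is the total Steenrod square
\cite[Theorem IV.1.15]{NS}, so $c\equiv1$ modulo $s$. Compare coefficients of
$x^2$ and $x^4$ in $\ell([2](x))=(\varphi_*[2])(\ell(x))$, using
\eqref{eq:curve}. This gives
\[
\varphi(a_1)=s,\qquad \varphi(a_3)=s+sc^2+s^2c=s^2+O(s^4).
\]
Since $f=a_3^3(a_1^3+a_3)/a_1^{12}$, we obtain
\begin{equation}\label{eq:J}
J\mapsto s^{-4}+s^{-3}+O(s^{-2}),\qquad \can(f)\mapsto s^{-8}+s^{-6}.
\end{equation}

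Next let $U=\pi_*(R\wedge Y)$ and $U_1=\pi_*(R_1\wedge Y)$. By
Theorem~\ref{thm:tmf}(4), $U$ is even, $v$-complete, and $v$-torsion-free, and
$U/v$ is one copy of $\F_2$ in each degree divisible by $8$. The cells of
$D^e$ filter $U_1$ by even shifts of $U$. Hence $U$ embeds in $U_1$ with
$v$-torsion-free quotient, so $U\cap v^kU_1=v^kU$. The module $U_1$ is free
over $\pi_*R_1/2$ on the bottom cell of $Y$ and one other class. On $BP_*Y$,
the map $v$ is $v_1$ times a unipotent matrix. Thus $v^kU_1=s^kU_1$.

It follows that the ring map $K\to\F_2((s))$ is injective, and that
$v^{-n}U_{2n}$ consists of the elements of valuation at least $-n$. So $K$ is
a complete subring whose non-zero elements have exactly the valuations in
$4\Z$. Such a ring is the Laurent series field on any element of valuation
$4$. Now \eqref{eq:J} proves (1) and (2). It also shows that $dJ/ds\neq0$ and
$d\,\can(f)/ds=0$. Therefore $d\,\can(f)/dJ=0$, which proves (3).
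\end{proof}

\begin{definition}
Let $Q$ be the pullback of $E_\infty$-rings
\[
Q=R\times_{B'}B,
\]
where $B\to B'$ is $L_{K(1)}\varphi$. Let $T$ be the $E_\infty$-ring in
$C_2$-spectra whose underlying ring is $\tmf$ with the trivial action, and
whose geometric fixed points are $\tau_{\geq0}Q$, glued along
$\tau_{\geq0}Q\to R$.
\end{definition}

\begin{lemma}\label{lem:gap}
The group $\pi_iQ$ is zero for $-7\leq i\leq-1$.
\end{lemma}

\begin{proof}
Apply the Mayer--Vietoris sequence and Lemma~\ref{lem:Tate}. The group
$\pi_{2n}(Q\wedge Y)$ has basis $J^k$ with $0\leq 4k\leq n$, and
$\pi_{2n-1}(Q\wedge Y)$ has basis $J^k$ with $n<4k<0$. So $\pi_i(Q\wedge Y)=0$
for $-10\leq i\leq-1$. By $2$-completeness, the same holds for $Q/\eta$. Thus
$\eta\colon\pi_{i-1}Q\to\pi_iQ$ is onto in this range. Now use $\eta^4=0$.
\end{proof}

\begin{theorem}\label{thm:T}
There is an equivalence of $C_2$-spectra $T\wedge D\simeq\tmf_1(3)$, and
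$MU_\R\wedge T$ is strongly even.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:D}, $T\wedge D$ and $\tmf_1(3)$ have the same cofree
completion. Their common Tate spectrum is $R\wedge\Phi D$. It is a homotopy
$MO$-module by Real orientability, so it is $K(1)$-acyclic. Since $B'\neq0$,
the complex $\Phi D$ is $K(1)$-acyclic. Therefore
$Q\wedge\Phi D\simeq R\wedge\Phi D$. Lemma~\ref{lem:gap} and the bound on the
cells of $\Phi D$ give
\[
\Phi(T\wedge D)=\tau_{\geq0}Q\wedge\Phi D\simeq\tau_{\geq0}(R\wedge\Phi D).
\]
So $T\wedge D$ is connective, and the cofiber of the map to its cofree
completion has homotopy only in negative degrees. This identifies $T\wedge D$
with the connective cover in Theorem~\ref{thm:tmf}(3).

Both $MU_\R\wedge D$ and $MU_\R\wedge D^\vee$ are strongly even. So the
splitting of $MU$ from $MU\wedge D^e$ lifts to a splitting of $MU_\R$ from
$MU_\R\wedge D$. Hence $MU_\R\wedge T$ is a retract of
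$MU_\R\wedge\tmf_1(3)$, which is a locally finite sum of spectra
$\Sigma^{2n,n}\tmf_1(3)$.
\end{proof}

\section{Motivic modular forms over $\Z[1/2]$}\label{sec:half}

\subsection{Realization}
Let $\cG$ be the symmetric monoidal $\infty$-category of pairs $(E,\psi)$,
where $E$ is a $2$-complete $C_2$-spectrum and $\psi$ is an automorphism of
$E^e$. We impose no relation between $\psi$ and the action of $C_2$.

Complex Betti realization satisfies \'etale hyperdescent. By rigidity
\cite{Bachmann}, it identifies $2$-complete \'etale motivic spectra over $\C$
with $2$-complete spectra. The latter category has a contractible space of
symmetric monoidal autoequivalences. Hence an automorphism of the field $\C$
induces a natural symmetric monoidal automorphism $\psi$ of the $2$-complete
Betti realization of spectra defined over $\Z[1/2]$. This is the stable form
of Sullivan's Galois symmetry. On $\mathbb{G}_m$ its degree is given by the
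cyclotomic character, and we choose the field automorphism so that this
degree is $3$. It then sends $\sqrt2$ to $-\sqrt2$.

Together with $C_2$-equivariant Betti realization \cite{HO}, this defines a
colimit-preserving symmetric monoidal functor $\re\colon\cC\to\cG$. Let
$\Sing$ be its right adjoint. There are exact sequences
\begin{equation}\label{eq:Sing}
\cdots\to\pi_{a+1}E^e\to\pi_{a,b}\Sing E\to\pi^{C_2}_{a,b}E
\xrightarrow{(3^{-b}\psi-1)\,\mathrm{res}}\pi_aE^e\to\cdots.
\end{equation}
Thus $\Sing$ preserves colimits. It follows that
$X\wedge\Sing E\simeq\Sing(\re X\wedge E)$, since this is clear for spheres.

\begin{lemma}\label{lem:QL}
The cofiber of $\MGL\to\Sing\re\MGL$ is negative.
\end{lemma}

\begin{proof}
The $C_2$-spectrum $\re H$ is the Eilenberg--Mac\,Lane spectrum of the
constant Mackey functor $\F_2$ \cite{HO}. Its homotopy is the sum of
$\F_2[\tau,\rho]$ and the negative cone, which lies in Chow degrees at most
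$-4$. The sequence \eqref{eq:Sing} adds a summand $x\F_2[\tau^{\pm1}]$ with
$x\in\pi_{-1,0}$. By Kummer theory, $[2]$ maps to $x\tau$, because $\psi$
exchanges the square roots of $2$ and complex conjugation fixes them. By
Lemma~\ref{lem:coeff}, $\pi_{*,*}H\to\pi_{*,*}\Sing\re H$ is injective, with
cokernel in negative Chow degrees.

Now use the slice filtration. It converges for $\Sing\re\MGL/2$ as well,
since $(\re F^q)^e$ and $\Phi\re F^q$ are $q$-connective.
\end{proof}

\subsection{The construction}

\begin{definition}
A $\re\MGL$-module $N$ in $\cG$ is \emph{even} if it is connective and
strongly even, and each $\pi_{2n}N^e$ is a finitely generated free
$\Z_2$-module on which $\psi$ acts by $3^n$.
\end{definition}

\begin{proposition}\label{prop:lift}
Let $E$ be a connective object of $\cG$ such that $\re\MGL\wedge E$ is even.
Put $X=C\Sing E$. Then the cofiber of $X\to\Sing E$ is negative, $X$ is pure
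and $\MGL$-complete, $M(X)=MU_*E^e$, and $\re X\to E$ is an equivalence.
\end{proposition}

\begin{proof}
Let $N$ be even. By \eqref{eq:even} and \eqref{eq:Sing},
\begin{equation}\label{eq:three}
\pi_{2n,n}\Sing N\cong\pi_{2n}N^e\cong\pi_{2n-1,n}\Sing N,
\qquad\pi_{2n-2,n}\Sing N=0.
\end{equation}
Write $\Gamma N$ for the $\MGL$-module obtained from $\Sing N$ by discarding
the homotopy in negative Chow degrees. Put $N^0=\re\MGL\wedge E$. By
Lemma~\ref{lem:cover}(3), the cofiber of $X\to\Sing E$ is negative and
$\MGL\wedge X=\Gamma N^0$.

Given an even module $N^s$, choose a map $F_s\to\Gamma N^s$ that is onto in
Chow degree zero, where $F_s$ is a locally finite sum of modules
$\Sigma^{2n,n}\MGL$ with $n\geq0$. Let $N^{s+1}$ be the fiber of
$\re F_s\to N^s$. This map is onto on $\pi^{C_2}_{2n,n}$, and hence on
$\pi^{C_2}_{2n+1,n}$ by \eqref{eq:even}. So $N^{s+1}$ is strongly even. In
particular its $\pi_{-1}$ vanishes, so it is connective and even.
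Lemma~\ref{lem:QL} gives $\Gamma\re F_s=F_s$, and we obtain cofiber sequences
\[
\Gamma N^{s+1}\to F_s\to\Gamma N^s.
\]
They give an exhaustive filtration of $\MGL\wedge X$ with quotients
$\Sigma^sF_s$. After smashing with $\one_0$, it becomes a free resolution of
$MU_*E^e$. Thus $X$ is pure, with the stated $M(X)$.

The $MU_\R$-Adams tower of $E/2$ converges. Indeed, its underlying terms
become arbitrarily highly connected, and its geometric fixed points form the
$MO$-Adams tower of the connective spectrum $\Phi E/2$. So $\Sing E$ is
$\MGL$-complete, and so is $X$ by Lemma~\ref{lem:cover}(1).

The cofiber of $\re\Gamma N^0\to N^0$ is the $s$-fold suspension of the
cofiber of $\re\Gamma N^s\to N^s$, which is connective. Hence it is zero, and
$\re X\to E$ is an $MU_\R$-equivalence. The functor $\re$ inverts
$\eta$-completion, because $\eta$ is nilpotent on underlying spectra and is
$\pm2$ on geometric fixed points. So $\re X$ is connective by
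Lemma~\ref{lem:cells}(2). An $MU_\R$-equivalence of connective $2$-complete
spectra is an equivalence.
\end{proof}

We regard $T$ as an $E_\infty$-ring in $\cG$, using the automorphism $\psi^3$
of $\tmf$.

\begin{theorem}\label{thm:half}
The $E_\infty$-ring $\mmf'=C\Sing T$ over $\Z[1/2]$ is pure and
$\MGL$-complete. We have $M(\mmf')=M$ as comodule algebras, and
$\re\mmf'\simeq T$ as $E_\infty$-rings.
\end{theorem}

\begin{proof}
The $C_2$-spectrum $MU_\R\wedge T$ is strongly even by Theorem~\ref{thm:T}.
Its underlying homotopy $M$ is torsion-free. So we may check rationally that
$\psi$ acts by $3^n$ in weight $n$, and this holds on both $MU_*$ and
$\pi_*\tmf$. Apply Proposition~\ref{prop:lift}.
\end{proof}

\section{Motivic modular forms over $\Z$}\label{sec:Z}

In this section the base is $\Z$. Let $u_*$ be right adjoint to the
restriction functor $u^*$ from cellular spectra over $\Z$ to cellular spectra
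over $\Z[1/2]$. It preserves homotopy groups, and it identifies the second
category with modules over $\Lambda=u_*\one$. Put $X=u_*\mmf'$. We omit $u_*$
in front of $\Sing$.

\subsection{Residues}

\begin{lemma}\label{lem:Lambda}
The $L$-module $\MGL_{*,*}(\Lambda/\one)$ is free on $[2]$. Thus
$\Lambda_0=\one_0$, and there is an $\MGL$-equivalence
$\Lambda/\one\to\Sigma^{-1,-1}\one_0$ taking $[2]$ to $1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:coeff}, $H_{*,*}(\Lambda/\one)$ is $\F_2$, generated by
$[2]$. The slice filtration puts $\MGL_{*,*}(\Lambda/\one)$ in Chow degree
one. Its groups $\Tor^L_*(\F_2,-)$ then compute $H_{*,*}(\Lambda/\one)$, so it
is free. The last map is the $1$-truncation.
\end{proof}

\begin{definition}
Let $N$ be a truncated $E_\infty$-$X_0$-algebra. A \emph{residue} with values
in $N$ is an $E_\infty$-derivation $\partial\colon X\to\Sigma^{-1,-1}N$ such
that $\partial[2]=1$.
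\end{definition}

We will define $\mmf$ as the fiber of a residue with values in $X_0$. Let
$\LL=X_0\wedge_XL_{X/\Lambda}$, where $L_{X/\Lambda}$ is the
$E_\infty$-cotangent complex. For an $X_0$-module $N$, put
\[
\cD(N)=\map_{X_0}(\LL,\Sigma^{-1,-1}N).
\]
The map $\Lambda\wedge(\Lambda/\one)\to L_\Lambda$ has $2$-connective fiber
\cite[Theorem 7.4.3.12]{HA}. So for truncated $N$, evaluation on $[2]$
identifies the space of derivations $\Lambda\to\Sigma^{-1,-1}N$ with the set
$\pi_{0,0}N$. Hence there is a natural obstruction in $\pi_{-1}\cD(N)$ to the
existence of a residue. When it vanishes, the homotopy classes of residues
form a torsor under $\pi_0\cD(N)$.

By purity, $X\wedge_\Lambda\one_0\to X_0$ is an $\MGL$-equivalence. Cellular
modules over periodic $\MGL$ are modules over an ordinary $E_\infty$-ring,
with Chow degree as the homotopical degree. Thus the $\MGL$-homology of $\LL$
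is computed by the $2$-completed $E_\infty$-cotangent complex of the map of
discrete rings $L\to M$.

The modular forms $c_4$ and $\Delta$ are primitives of $M$, so they belong to
$\pi_{2*,*}X_0$. Define truncated $X_0$-algebras
\[
N_1=X_0[c_4^{-1}],\qquad N_2=X_0[\Delta^{-1}]^\wedge_j,\qquad
N_{12}=N_2[c_4^{-1}].
\]

\begin{lemma}\label{lem:ss}
There is a unique residue $\partial_2$ with values in $N_2$.
\end{lemma}

\begin{proof}
The sequence $(2,v_1)$ is regular on $L$ and on $M$. The stack of
supersingular elliptic curves is \'etale over $\F_2$. By Lazard's theorem, the
scheme of isomorphisms between two formal groups of the same finite height is
pro-\'etale. So the cotangent complex of
$L/(2,v_1)\to M/(2,v_1)[\Delta^{-1}]$ vanishes. Since $c_4\equiv v_1^4$ modulo
$2$, the $\MGL$-resolution shows that $\cD$ vanishes on
$X_0[\Delta^{-1}]/(2,j)$. By completeness, $\cD(N_2)=0$.
\end{proof}

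\begin{lemma}\label{lem:cusp}
If there is a residue with values in $N_1\times_{N_{12}}N_2$, then there is
one with values in $X_0$.
\end{lemma}

\begin{proof}
The cofiber of $X_0\to N_1\times_{N_{12}}N_2$ is $\Sigma^{-1}N$, where
$N=X_0/(c_4^\infty,\Delta^\infty)$. It suffices to show that
$\pi_1\cD(N/2)=0$, for then the map of obstruction groups is injective.

Let $M'=MU_*\tmf_1(3)$. By Lemma~\ref{lem:D}, it is free over $M$, with $1$
as a basis element. So $(2,c_4,\Delta)$ is regular on $M$ by
\eqref{eq:curve}, and $\MGL_{*,*}(N/2)=M/(2,c_4^\infty,\Delta^\infty)$ lies in
Chow degree zero. Hence $\pi_1\cD(N/2)$ embeds in the group of comodule
derivations $M\to M/(2,c_4^\infty,\Delta^\infty)$ that raise weight by one.
A non-zero value of least weight of such a map is a primitive of positive
weight. But the primitives embed in those of the extended comodule
$M'/(2,c_4^\infty,\Delta^\infty)$. These are
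$\F_2[a_1,a_3]/(a_1^\infty,a_3^\infty)$, which lies in negative weights.
\end{proof}

\subsection{The ordinary locus}
Let $L_v$ be Bousfield localization with respect to $\MGL[v_1^{-1}]$. For
bounded $N$, we have
\[
L_vN=\Tot\bigl((\MGL^{\wedge\bullet+1}\wedge N)[v_1^{-1}]\bigr),
\]
because $v_1$ is invariant modulo $2$ and smashing with $\MGL$ commutes with
uniformly bounded totalizations. Thus $L_v$ preserves negative objects, and on
bounded $X_0$-modules it inverts $c_4$.

Let $P=B\mu_2$ be the complement of the zero section in $\mathcal{O}(-2)$ over
$\mathbb{P}^\infty$. We write $N^P$ for the cellular function object from
$P_+$ to $N$. For an $\MGL$-module $N$, the Gysin sequence computes
$\pi_{*,*}N^P$ from the kernel and cokernel of $[2](t)$ on
$(\pi_{*,*}N)[[t]]$. Put $W=L_v(N_2^P)$.

\begin{lemma}\label{lem:groups}\mbox{}
\begin{enumerate}
\item We have $\pi_{1,1}N_1=\F_2[f]\eta$, $\pi_{1,1}N_{12}=\F_2((j))\eta$, and
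$\pi_{0,1}N_1=0$.
\item The group $\pi_{0,0}(W/2)$ is an $\F_2((j))$-algebra, and
$\pi_{1,1}(W/2)$ is free over it on $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:tmf}(1), the $\MGL$-resolution identifies
$\pi_{2n-s,n}(N_1/2)$ with $H^s(\omega^n)$ on the stack of cubic curves in
characteristic $2$ with $c_4$ invertible. The curve $y^2+xy=x^3+f$ identifies
this stack with $\Spec\F_2[f]\times B\{\pm1\}$. So
$\pi_{*,*}(N_1/2)=\F_2[f,v_1^{\pm1},\eta]$.

For $N=X_0[\Delta^{-1}]/(2,j^k)$, the series $[2](t)$ has Weierstrass degree
$4$ and cuts out the $2$-torsion $\mathcal{E}[2]$ of the universal curve. So
$\pi_{*,*}N^P$ is the cohomology of
$\mathcal{O}_{\mathcal{E}[2]}\otimes\omega^*/j^k$ on the stack of elliptic
curves in characteristic $2$. Coherent cohomology groups of this stack are
finitely generated over $\F_2[j]$. Passing to the limit and inverting $j$
therefore tensors them with $\F_2((j))$. Since $-1$ acts trivially on
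$\mathcal{E}[2]$, this proves (2). With a point in place of $P$, it gives
$\pi_{*,*}(N_{12}/2)=\F_2((j))[v_1^{\pm1},\eta]$.

The Bocksteins for $N_1$ and $N_{12}$ are linear over $\F_2[f]$ and
$\F_2((j))$, and send $v_1^m\eta^s$ to $mv_1^{m-1}\eta^{s+1}$. They are exact,
so the integral groups are their images. This proves (1).
\end{proof}

We next bring in classes from $K(1)$-local homotopy theory. Put
\[
\Theta=\pi_0B^{h\psi},\qquad\Theta'=\pi_0(B')^{h\psi},\qquad
\Theta''=\pi_0\bigl(L_{K(1)}(\tmf^{hC_2})\bigr)^{h\psi},
\]
where $(-)^{h\psi}$ is the fiber of $\psi^3-1$. In each of these rings, let
$\epsilon$ be the boundary of the classical Hopf map in $\pi_1$. Then
$2\epsilon=\epsilon^2=0$.

\begin{lemma}\label{lem:compare}
There are compatible ring maps $\Theta\to\pi_{0,0}L_vX$ and
$\Theta''\to\pi_{0,0}L_v(X^P)$, taking $\epsilon$ to $\eta[2]$.
\end{lemma}

\begin{proof}
For an $E_\infty$-ring $E$ in $\cG$, let $E_1$ be the cofree $C_2$-spectrum on
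$L_{K(1)}E^e$. The map $\Sing E\to\Sing E_1$ is an $L_v$-equivalence. Indeed,
$\re\MGL[v_1^{-1}]/2$ has trivial geometric fixed points, and its underlying
spectrum has the Bousfield class of $K(1)$. If $C_2$ acts trivially on $E^e$,
we get ring maps
\[
\pi_0(L_{K(1)}E^e)^{h\psi}\to\pi_{0,0}\Sing E_1\to\pi_{0,0}L_v\Sing E.
\]
This applies to $E=T$. It also applies to $E=T^{\re P}$, with
$E^e=\tmf^{hC_2}$, because over $\Z[1/2]$ the map from the constant space
$BC_2$ to $P$ is an equivalence on underlying realizations.

Let $N$ be the cofiber of $X\to\Sing T$. It is negative, so
$\pi_{0,0}L_vX=\pi_{0,0}L_v\Sing T$. For the second ring map, we need $N^P$ to
be negative as well. By the Gysin sequence, only Chow degree zero of $N^P/2$
is in question. The fiber of $N\to\MGL\wedge N$ has negative suspension, so
this group embeds in the corresponding group for $\MGL\wedge N$. By
\eqref{eq:three}, the latter is the kernel of $[2](t)$ on $(M/2)[[t]]$. It is
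zero because $v_1$ is not a zero divisor.

Finally, the class $[2]\colon S^0\to\mathbb{G}_m$ has null equivariant
realization, since $2$ is positive. So in \eqref{eq:Sing} it is the boundary
of a $2$-adic integer, which is odd by the proof of Lemma~\ref{lem:QL}.
Multiplying by $\eta$ gives $\epsilon$.
\end{proof}

By $q$-expansion, $\psi^3$ fixes $f$. So $\Theta\to\pi_0B$ is onto, with
kernel $\epsilon\F_2[f]$. Let $\tilde f\in\Theta$ be a lift of $f$. After
applying $L_v$, we can evaluate residues on $\tilde f$.

\begin{lemma}\label{lem:ord}
For $N=N_1$ and $N=N_{12}$, the map $\partial\mapsto\partial\tilde f$ is a
bijection from homotopy classes of residues with values in $N$ to
$\pi_{1,1}N$.
\end{lemma}

\begin{proof}
Let $Z$ be the cofiber of $d\tilde f\colon N_1\to L_v\LL$. By Lazard's theorem
in height one, the cotangent complex of
$(L/2)[v_1^{-1}][f]\to(M/2)[v_1^{-1}]$ vanishes. So after inverting $v_1$, the
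$\MGL$-homology of $Z$ comes by base change from the cofiber of
$df\colon\Z[f]\to L_{\Z[f]/\Z}$. This cofiber is $2$-connective
\cite[Section 25.3.5]{SAG}. It is rationally trivial and almost perfect, so
its $\pi_2$ is bounded torsion. On the other hand, $N$ is truncated, so its
$\MGL$-homology is torsion-free in Chow degree zero. The $\MGL$-resolution of
$N$ now shows that there are no non-zero $X_0$-module maps from $Z$ to
$\Sigma^{-1,-1}N$ or to $\Sigma^{0,-1}N$.

Hence $\pi_0\cD(N)\cong\pi_{1,1}N$, and $\pi_{-1}\cD(N)$ embeds in
$\pi_{0,1}N$. By Lemma~\ref{lem:groups}, a residue exists for $N_1$, and
therefore for $N_{12}$.
\end{proof}

\subsection{The operation $\theta$}
The ring $\pi_0$ of a $K(1)$-local $E_\infty$-ring has a natural operation
$\theta$ \cite{Hopkins}, with
\[
\theta(x+y)=\theta(x)+\theta(y)-xy,\qquad
\theta(xy)=x^2\theta(y)+y^2\theta(x)+2\theta(x)\theta(y).
\]
By naturality, $\theta(\epsilon)\in\Theta$ is the boundary of a class from
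$\pi_1L_{K(1)}S$, whose image in $\pi_1B$ is $\{0,\eta\}$. So
$\theta(\epsilon)=\lambda\epsilon$ for some $\lambda\in\F_2$. The value of
$\lambda$ will not matter.

\begin{lemma}\label{lem:theta}
The lift $\tilde f$ can be chosen so that
$\theta(\tilde f)\equiv h(\tilde f)^2+\epsilon g(\tilde f)$ modulo $2$, where
$h$ and $g$ are polynomials and $g(f)\in f^2\F_2[f]$.
\end{lemma}

\begin{proof}
In $\Z_2[[q]]$, we have $\theta(f)=(f(q^2)-f^2)/2$. Let $\delta=q\,d/dq$. Then
$\delta f=fE_6/E_4\equiv f$ modulo $2$, so
$\delta\theta(f)=(\delta f)(q^2)-f\,\delta f\equiv0$. Thus $\theta(f)$ is a
square in $\F_2[f]$. This gives the congruence for some $h$ and $g$.

By Theorem~\ref{thm:tmf}(6), there is a map of $\theta$-rings
\[
\Theta\to\pi_0(KO[q]/q^2)^{h\psi}=\Z_2[\epsilon,q]/(2\epsilon,\epsilon^2,q^2),
\]
and $\theta(q)=0$ in the target. After adding $\epsilon$ if necessary,
$\tilde f$ maps to a multiple of $q$. Then $\theta(\tilde f)$ maps to zero by
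the product formula. So $h(0)+\epsilon g(q)\equiv0$ modulo $(2,q^2)$.
\end{proof}

\begin{proposition}\label{prop:polynomial}
For this lift, write $\partial_2\tilde f=b\eta$ with $b\in\F_2((j))$. Then
$b\in\F_2[f]$.
\end{proposition}

\begin{proof}
Apply $L_v((-)^P)$ to $\partial_2$. By Lemma~\ref{lem:compare}, we obtain a
ring map $\Theta''\to\pi_{0,0}(W/2)$ that kills $\epsilon$, and a derivation
\[
\partial\colon\Theta''\to\pi_{1,1}(W/2),\qquad
\partial\epsilon=\eta,\qquad\partial\tilde f=b\eta.
\]
It vanishes on squares and on multiples of $2$. By $K(1)$-local Tate vanishing
\cite{HS}, $L_{K(1)}(\tmf^{hC_2})\simeq B^{hC_2}\times B'$. So
$\Theta'=e\Theta''$ for an idempotent $e$, and the projection commutes with
$\theta$.

We first check that $e$ is non-zero in $\pi_{0,0}(W/2)$. Replace $N_2$ by the
$j$-completion of $\MGL\wedge X_0[\Delta^{-1}]$. This maps $\pi_{0,0}(W/2)$ to
the target of
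\[
M[[t]]/(2,[2](t))\,[v_1^{-1}]\to
M[\Delta^{-1}]^\wedge_j[[t]]/(2,[2](t))\,[v_1^{-1}].
\]
The source is the part of $\pi_{*,*}L_v((\MGL\wedge X)^P)/2$ in Chow degree
zero. Realization identifies it with
$\pi_*L_{K(1)}((MU\wedge\tmf)^{hC_2})/2$, compatibly with the maps from
$\Theta''$. There a power of $t$ kills $1-e$, since the Tate construction
inverts $t$. But $t$ is not nilpotent in the target, where $[2](t)$ has
Weierstrass degree $4$ and leading term $v_1t^2$. So $e\neq0$.

Next, $\psi^3$ acts trivially on $\pi_0B'$. It fixes $\varphi(f)$ by
naturality of $\varphi$, so it is the identity on $K$ by
Lemma~\ref{lem:Tate}. If it is the identity modulo $2^k$, then
$(\psi^3-1)/2^k$ induces a derivation of $K$ that kills $J$, and this must be
zero. Since $\pi_1B'=\eta\,\pi_0B'$, we conclude that
$\Theta'/(2,\epsilon)=K$.

By Lemma~\ref{lem:Tate}(3), we can now write $e\tilde f=y^2+2z+\epsilon c$ in
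$\Theta'$. The formulas for $\theta$ give
\[
e\,\theta(\tilde f)\equiv z^2+\epsilon(\lambda c^2+\tilde fc)\pmod 2.
\]
Apply $\partial$ to these two identities, using Lemmas~\ref{lem:groups}(2) and
\ref{lem:theta}. In $\pi_{0,0}(W/2)$ we find that $eb=c$ and
$eg(f)=\lambda c^2+fc$. Since $e\neq0$, it follows that
\[
\lambda b^2+fb=g(f)\quad\text{in }\F_2((j)).
\]
Write $b/f=w_0+w_1$ with $w_0\in\F_2[f]$ and $w_1\in j\F_2[[j]]$. Because
$g(f)/f^2$ is a polynomial in $f$, we have $\lambda w_1^2+w_1=0$. Hence
$w_1=0$.
\end{proof}

\subsection{The spectrum $\mmf$}
By Proposition~\ref{prop:polynomial} and Lemmas~\ref{lem:groups} and
\ref{lem:ord}, some residue with values in $N_1$ agrees with $\partial_2$ in
$N_{12}$. By Lemma~\ref{lem:cusp}, there is a residue $\partial$ with values
in $X_0$.

\begin{definition}
Let $\mmf$ be the pullback of the two $E_\infty$-maps
$X\to X\oplus\Sigma^{-1,-1}X_0$ determined by $\partial$ and by $0$. Its
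underlying spectrum is the fiber of $\partial$.
\end{definition}

\begin{theorem}\label{thm:Z}
The $E_\infty$-ring $\mmf$ over $\Z$ is pure and $\MGL$-complete, with
$M(\mmf)=M$. The map $u^*\mmf\to\mmf'$ is an $\MGL$-equivalence. The
equivariant Betti realization of $\mmf$ is $T$, and its complex Betti
realization is $\tmf$.
\end{theorem}

\begin{proof}
On $\MGL$-homology, $\partial$ kills $M$ for degree reasons, so
$\partial([2]m)=m$ for $m\in M$. Hence $\partial$ is onto. So $\mmf$ is
connective, with $\MGL_{2*,*}\mmf=M$.

Let $G$ be the fiber of $\MGL\wedge\mmf\wedge\one_0\to\MGL\wedge X_0$. It is
$1$-connective. Let $G'$ be the cofiber of
$\MGL\wedge\mmf\wedge\Lambda\to\MGL\wedge X$. Dividing both terms by
$\MGL\wedge\mmf$ and using Lemma~\ref{lem:Lambda}, we find that
$G'\simeq\Sigma^{0,-1}G$. On the other hand,
$G'\wedge_\Lambda\one_0\simeq\Sigma G$ by purity of $\mmf'$. If $G$ is
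$n$-connective, then $G'$ is $(n+2)$-connective, so $G$ is $(n+1)$-connective.
Thus $G=G'=0$. This proves purity and the claim about $u^*\mmf$.

The spectrum $\mmf$ is $\MGL$-complete because $X$ and $X_0$ are. Its
realization is connective by Lemma~\ref{lem:cells}(2), and maps to $T$ by an
$MU_\R$-equivalence. This map is therefore an equivalence.
\end{proof}

\section{The cohomology of $\mmf$}\label{sec:cohomology}

\begin{theorem}\label{thm:cohomology}
Let $S$ be any scheme. Over $S$, the $H$-module $H\wedge\mmf$ is free, with
generators in the bidegrees of \eqref{eq:size}, and
\[
H^{*,*}(\mmf)\cong\SA//\SA(2).
\]
The same is true of $\mmf'$ over any $\Z[1/2]$-scheme.
\end{theorem}

\begin{proof}
First let $X$ be $\mmf$ over $\Z$, or $\mmf'$ over $\Z[1/2]$. By
Lemma~\ref{lem:cells}, $X$ has one cell of dimension $(0,0)$, and the others
have positive weight. So there is a map $\iota\colon X\to H$ extending the
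unit. The spectrum $H$ is pure, with $M(H)=H_*(MU;\F_2)$. This comodule is
extended from $\F_2$, so it receives only one non-zero map from $M$. Hence
$M(\iota)$ is the composition
\[
M\to M'\to M'/(2,v_1,v_2)=H_*(MU;\F_2),
\]
where $M'=MU_*\tmf_1(3)$.

Apply $\Tor^L_*(\F_2,-)$. By Lemma~\ref{lem:D}, $M'\cong M\otimes_LMU_*D^e$.
So the first map induces an injection, and multiplies the Poincar\'e series by
that of $\F_2[\xi_1,\xi_2]/(\xi_1^4,\xi_2^2)$. The sequence $(2,v_1,v_2)$ is
regular on $M'$ and acts as zero on $\Tor$. So the second map induces an
injection, and multiplies the series by that of $E(\tau_0,\tau_1,\tau_2)$. By
Lemma~\ref{lem:cells}(1),
\[
\pi_{*,*}(H\wedge\one_0\wedge X)\to
\pi_{*,*}(H\wedge\one_0\wedge H)=\overline{\SA}{}^\vee
\]
is injective, and its source has the dimensions of \eqref{eq:size}.

Choose Milnor monomials spanning a complement to the image, and let $F$ be the
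summand of $H\wedge H$ that they generate. The map
$(H\wedge X)\oplus F\to H\wedge H$ is an equivalence after smashing with
$\one_0$, so it is an equivalence. Thus $H\wedge X$ is free on the stated
generators, and $\iota^*\colon\SA\to H^{*,*}X$ is onto.

Every generator except the bottom one has weight at least $4$. So restriction
along the unit is injective on $H^{*,*}X$ in weights at most $3$. Hence
$\Sq1$, $\Sq2$, and $\Sq4$ annihilate $\iota$, and we obtain a surjection
$\SA//\SA(2)\to H^{*,*}X$. It splits over $\M_2$, and by \eqref{eq:size} it is
an isomorphism after applying $\F_2\otimes_{\M_2}-$. It is an isomorphism by
the graded Nakayama lemma.

Dually, the sequence of free $H$-modules
\[
0\to H\wedge X\to H\wedge H\xrightarrow{(\Sq1,\Sq2,\Sq4)}
H\wedge(\Sigma^{1,0}H\vee\Sigma^{2,1}H\vee\Sigma^{4,2}H)
\]
is split exact, with image a summand. Duality causes no trouble, because each
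module has finitely many generators in each coweight. The sequence remains
split exact over $S$. Taking $H$-module maps into $H$ finishes the proof.
\end{proof}

\begin{corollary}
Work over a field of characteristic not $2$. Let $Z$ be a finite cell complex
such that $H\wedge Z$ is a free $H$-module. There is a conditionally
convergent spectral sequence
\[
\Ext_{\SA(2)}(H^{*,*}Z,\M_2)\Rightarrow
\pi_{*,*}\bigl((\mmf\wedge Z)^\wedge_{2,\eta}\bigr).
\]
\end{corollary}

\begin{proof}
Take the Adams spectral sequence of $\mmf\wedge Z$. Theorem~\ref{thm:cohomology}
and change of rings identify its $E_2$-term. By Lemma~\ref{lem:cells},
$\mmf/(2,\eta)$ is connective in the homotopy $t$-structure. So
\cite[Theorem 2.3]{BO} identifies the abutment.
\end{proof}

\begin{remark}
The standard Hopf invariant argument shows that there is no further case.
Over a field of characteristic not $2$, suppose that $H\wedge X$ is free of
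finite type and that $H^{*,*}X\cong\SA//\SA(n)$. The \'etale realization of
$X$ over an algebraic closure has cyclic cohomology, whose first non-zero
group of positive degree is in degree $2^{n+1}$. By Adams' theorem
\cite{Adams}, $n\leq2$. So the realizable quotients are exactly the
cohomologies of $H\Z$, $kq$, and $\mmf$.
\end{remark}

\end{document}
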